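\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\findemo}{\hfill$\Box$\vspace{1.5ex}}
\newcommand{\R}{\mathbb R}

\begin{document}
\setlength{\parindent}{0mm}
\setlength{\parskip}{0.6ex}
\title{MAXIMAL PLANE CURVES OF LARGE DEGREE: THE NUMBER OF ALGEBRAIC, SYMMETRIC AND PSEUDOHOLOMORPHIC REAL SCHEMES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first part of Hilbert's sixteenth problem asks for the arrangements of ovals of the real plane curves of degree $d$ which have the maximal number of components. We determine the order of growth of the number of these arrangements: its logarithm lies between two positive multiples of $d^2$. The best lower bound previously known to us had order $d^{3/2}$. The new bound is already attained by algebraic $M$-curves which are symmetric with respect to a line. So, up to a constant factor in the exponent, these curves realize as many real schemes as all real pseudoholomorphic curves together, and combinatorial patchworking produces only an exponentially small fraction of the real schemes of $M$-curves.
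\end{abstract}
\tableofcontents

\section{Introduction and statements of results}

\subsection{Brief history}

A. Harnack \cite{Har} proved that the real part of a nonsingular real plane curve of degree $d$ has at most $\frac{(d-1)(d-2)}2+1$ connected components, and that this bound is attained. Curves which attain it are called \textit{$M$-curves}. It is for these curves that D. Hilbert \cite{Hil} asked how the components can be placed in $\R P^2$. The isotopy type of the real part is called the \textit{real scheme} of the curve, and we say \textit{$M$-scheme} for the real scheme of an algebraic $M$-curve.

The list of $M$-schemes is known up to degree $7$ (see \cite{V1}). In degree $8$, S. Yu. Orevkov \cite{O1} obtained the list for real pseudoholomorphic $M$-curves, and six of its items are still undecided for algebraic curves. The comparison of the two categories is known as the real symplectic isotopy problem. E. Brugall\'e \cite{Br} carried it out in degree $7$ for \textit{symmetric} curves, that is, curves invariant under a reflection of the plane. He showed that symmetry excludes some $M$-schemes, and that the two categories differ for dividing symmetric curves. Orevkov \cite{O3} later found complex orientations which are realizable pseudoholomorphically but not algebraically.

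No list is in sight for large $d$. One can still ask how long the lists are, and how much each of the three conditions (maximal, algebraic, symmetric) shortens them. The basic result is the following. A \textit{T-curve} is a curve obtained by Viro's combinatorial patchworking from a primitive convex triangulation. We write $u_d\asymp v_d$ if $u_d/v_d$ stays between two positive constants for large $d$.

\begin{thm}[Orevkov, Kharlamov, \cite{OK}]\label{thm OK}
Let $A_d$ be the number of real schemes of nonsingular real algebraic curves of degree $d$, and let $M_d^T$ be the number of real schemes of maximal T-curves of degree $d$. Then
$$\log A_d\asymp d^2\qquad\textrm{and}\qquad \log M^T_d\asymp d^{3/2}.$$
\end{thm}

The constant in the upper bound for $A_d$ was improved in \cite{KO}. For the number $M_d$ of all $M$-schemes, Theorem \ref{thm OK} places the order of $\log M_d$ between $d^{3/2}$ and $d^2$. As far as we know, this gap had not been narrowed.

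The difficulty is that the known constructions of $M$-curves leave little freedom. By a theorem of B. Haas \cite{Haa}, every maximal T-curve comes from a Harnack curve by twists along paths of one or two edges which end on the boundary of the Newton triangle. This description has recently been used to enumerate the maximal T-curves of degrees $8$ and $9$ \cite{GJKW}. In even degree, non-primitive triangulations give no further $M$-scheme \cite{De}. We show here that $M$-curves are nevertheless as numerous as the Harnack bound allows, up to a constant factor in the exponent.

The results are stated in the next subsection. Section \ref{prelim} recalls what we need about patchworking. In section \ref{blocks} we introduce a class of maximal curves, called blocks, and enclose ovals of several blocks in one new oval. Section \ref{multiple} contains the main construction, a perturbation of a multiple hyperelliptic curve. The real schemes are counted in section \ref{count}.

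\subsection{Enumeration results}

Let $S_d$ be the number of real schemes of nonsingular symmetric algebraic $M$-curves of degree $d$. Let $P_d$ be the number of real schemes of all nonsingular real pseudoholomorphic curves of degree $d$ in $\R P^2$. Then $S_d\le M_d\le A_d\le P_d$.

\begin{thm}\label{main}
For every $d\ge 2^{17}$ one has
$$2^{-30}d^2\ \le\ \log_2S_d\ \le\ \log_2 M_d\ \le\ \log_2P_d\ \le\ d^2 .$$
In particular $\log M_d\asymp d^2$.
\end{thm}
\textit{Proof. }The upper bound is Proposition \ref{upper}, and the lower bound is Proposition \ref{lower}.~\findemo

\begin{cor}\label{cor T}
There is a constant $c>0$ such that, for large $d$, the proportion of the $M$-schemes of degree $d$ which are realizable by T-curves is less than $e^{-cd^2}$. The same is true among the real schemes of symmetric algebraic $M$-curves.
\end{cor}
\textit{Proof. }Compare Theorems \ref{thm OK} and \ref{main}.~\findemo

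The construction also shows that every arrangement of ovals occurs in $M$-curves of small degree. The \textit{depth} of an arrangement is the largest number of ovals in a nest.

\begin{thm}\label{universal}
Consider any arrangement of $n\ge1$ ovals of depth at most $h$. For every $d\ge 330\,h^2\sqrt n$, it can be obtained by erasing components of a nonsingular symmetric algebraic $M$-curve of degree $d$.
\end{thm}
\textit{Proof. }This follows from Propositions \ref{plane} and \ref{any tree}.~\findemo

For fixed $h$, the order $\sqrt n$ cannot be improved, by the Harnack bound. Applied to a union of disjoint copies of a fixed arrangement, the theorem gives $M$-curves which contain a number of copies proportional to $d^2$.

\textbf{Remark. }We have not tried to optimize the constants. We do not prove that $d^{-2}\log M_d$ converges, and our results do not decide whether every real scheme of a pseudoholomorphic $M$-curve is algebraically realizable in the same degree.

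The proof alternates two operations on maximal curves whose Newton polygon is a triangle. The first one puts several triangles side by side and surrounds one chosen oval of each curve by a new oval. It creates many real schemes, but it makes the triangle long and thin, and a thin triangle fills little of the Newton triangle of a plane curve. The second operation roughly doubles the height and halves the base, while preserving maximality and the old ovals. The relative increases of area form a convergent series, so the two operations can be repeated indefinitely at a bounded total cost.

Counting recursively nested configurations goes back to \cite{OK}, and the first operation is a form of Haas's twist. The second one belongs to the family of perturbations of multiple curves started by A. Wiman \cite{Wi} and iterated by Orevkov \cite{O2}. It is also related to the patchworking of branches with several Puiseux pairs by P. D. Gonz\'alez P\'erez and J.-J. Risler \cite{GR}. The new point is that an \textit{arbitrary} block can be inserted in the perturbation, and that it accounts for almost all the ovals of the result.

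\section{Preliminaries}\label{prelim}

\subsection{Charts and patchworking}

We refer to \cite{V1} and \cite{V2} for the material of this subsection. All polygons are convex and have integer vertices. The number of interior integer points of $\Delta$ is denoted by $I(\Delta)$. A segment is \textit{primitive} if its integer length is $1$, and a triangle is \textit{primitive} if its area is $1/2$.

Let $f(x,y)$ be a real Laurent polynomial with two-dimensional Newton polygon $\Delta$. Up to a monomial factor, its truncation to an edge is a polynomial in one monomial variable, whose degree is the integer length of the edge. We call $f$ \textit{non-degenerate} if it defines a nonsingular curve in $(\mathbb C^*)^2$ and all these truncations have simple roots.

The moment map identifies each open quadrant $\sigma\in\{+,-\}^2$ with the interior of a copy $\Delta^\sigma$ of $\Delta$. The closure of the image of $\{f=0\}$ in the four copies is the \textit{chart} of $f$. A real root of the truncation to an edge gives an endpoint of the chart on this edge in exactly two of the copies. Identifying these pairs of endpoints, one obtains the real part of a nonsingular curve of genus $I(\Delta)$ in the toric surface associated to $\Delta$. This real part has at most $I(\Delta)+1$ components. We say that $f$ is \textit{maximal} if it is non-degenerate and this bound is attained.

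\begin{thm}[Viro]\label{viro}
Let $\Delta=\bigcup\Delta_k$ be a subdivision into the domains of linearity of a convex piecewise linear function $\nu$. Let $c_{ij}$ be real numbers such that each $f_k=\sum_{(i,j)\in\Delta_k}c_{ij}x^iy^j$ is non-degenerate with Newton polygon $\Delta_k$. Then for small $\theta>0$ the polynomial $\sum c_{ij}\theta^{\nu(i,j)}x^iy^j$ is non-degenerate. Its chart is isotopic to the union of the charts of the $f_k$, by an isotopy which preserves the faces of the $\Delta^\sigma$.
\end{thm}

Such a subdivision is called \textit{convex}, and the resulting polynomial is called a \textit{patchwork} of the $f_k$.

Suppose that $\Delta$ lies in the half-plane $j\ge0$ and meets the axis $j=0$. An \textit{oval of $f$} is a compact component of $\{f=0\}\subset\R^*\times\R$. Note that it may cross the line $y=0$. The \textit{tree} of an oval $O$ is the rooted tree formed by $O$ and the ovals inside it, ordered by inclusion and considered up to isomorphism. If $\Delta$ and all the $\Delta_k$ are placed in this way, each oval of $f_k$ gives an oval of the patchwork with the same tree.

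A \textit{rescaling} of $f$ is a polynomial $c_0f(c_1x,c_2y)$ with $c_0,c_1,c_2\in\R^*$. Rescalings preserve maximality and the trees of ovals.

\begin{lemma}\label{rescale}
By a rescaling one can give arbitrary non-zero values to the coefficients of $f$ at the two ends of a primitive edge. If $\Delta$ is a triangle whose edges have odd integer lengths, one can do so at its three vertices.
\end{lemma}
\textit{Proof. }The points in question are affinely independent, which takes care of the absolute values. They are distinct modulo $2$, hence affinely independent over $\mathbb Z/2\mathbb Z$, which takes care of the signs.~\findemo

\begin{lemma}\label{bridge}
Cut $\Delta$ along primitive segments which have their ends on $\partial\Delta$ and do not cross. This subdivision is convex, and a patchwork of maximal polynomials along it is maximal.
\end{lemma}
\textit{Proof. }Take for $\nu$ the sum of the distances to the lines which contain the segments. We have $I(\Delta)=\sum I(\Delta_k)$. Each segment carries one real root, so the gluing along it is a connected sum of two components. Since the dual graph of the subdivision is a tree, we get $\sum I(\Delta_k)+1$ components.~\findemo

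\subsection{Harnack polynomials}

\begin{defi}\label{laced}
Let $e$ be an edge of $\Delta$ of integer length $r$, and let $v$ be one of its ends. Suppose that the truncation of $f$ to $e$ has $r$ real roots of the same sign. They give points $p_1,\dots,p_r$ on $e$, numbered starting from $v$, in two copies $\Delta^\sigma$ and $\Delta^{\sigma'}$. We say that $e$ is laced, with initial quadrant $\sigma$ at $v$, if for $1\le i<r$ the points $p_i$ and $p_{i+1}$ are joined by an arc of the chart which lies in $\Delta^{\sigma'}$ for $i$ odd and in $\Delta^\sigma$ for $i$ even.
\end{defi}

We recall the combinatorial form of Harnack's construction (see \cite{It}, \cite{Haa}). A \textit{Harnack distribution} is a sign function on $\mathbb Z^2$ which depends only on the class modulo $2$, and whose four values have product $-1$. An example is $(-1)^{ij}$. Consider the monomials with these signs as coefficients. In each quadrant, exactly one class has a sign opposite to the three others, and each class does so in exactly one quadrant. Denote by $\sigma(v)$ this quadrant for the class of $v$.

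The vertices of a primitive triangle belong to three different classes. Hence the patchwork of trinomials defined by a primitive triangulation of $\Delta$ and a Harnack distribution consists of the following pieces:
\begin{itemize}
\item for each interior integer point $v$, an empty oval around $v$ in $\Delta^{\sigma(v)}$;
\item for each integer point $v\in\partial\Delta$, an arc around $v$ in $\Delta^{\sigma(v)}$, which joins the two primitive segments of $\partial\Delta$ adjacent to $v$.
\end{itemize}
A non-degenerate polynomial with such a chart, and with the corresponding signs at the vertices of $\Delta$, is called a \textit{Harnack polynomial}. It is maximal, and each of its edges is laced, with initial quadrant $\sigma(v)$ at an end $v$. A rescaling of a Harnack polynomial is a Harnack polynomial.

\begin{lemma}\label{harnack}
Let $e$ be an edge of a polygon $\Delta$ and $v$ an end of $e$. Let $f_e$ be a polynomial with Newton polygon $e$ whose roots are real, simple and of the same sign. Let $\sigma$ be either of the two quadrants in which $f_e$ vanishes. Then there is a Harnack polynomial with Newton polygon $\Delta$, with truncation $f_e$, and with $\sigma(v)=\sigma$.
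\end{lemma}
\textit{Proof. }The coefficients of $f_e$ are non-zero, and their signs depend only on the class modulo $2$. These signs extend in two ways to a Harnack distribution. The two extensions are exchanged by the sign change of the coordinates which exchanges the two quadrants in the statement. So one of them satisfies $\sigma(v)=\sigma$.

Choose an integer point $u\in\Delta$ at integer distance $1$ from $e$. Any primitive triangulation provides one. Let $\Delta_0$ be the convex hull of $e$ and $u$. Starting from the set of integer points of $\Delta$, remove one at a time a vertex of the convex hull which does not belong to $\Delta_0$, until only the points of $\Delta_0$ remain. Now put the points back in the reverse order, joining each of them to the primitive boundary segments which it sees. The edge $e$ is never seen. We obtain a subdivision of $\Delta$ into $\Delta_0$ and primitive triangles. It is convex: take $\nu=0$ on $\Delta_0$ and rapidly increasing values at the successive points.

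Use the coefficients of $f_e$ on $e$, and the Harnack signs elsewhere. In suitable monomial coordinates, the polynomial on $\Delta_0$ defines the graph of a polynomial in one variable with simple real roots of the same sign. Up to isotopy its chart does not depend on the position of the roots. So it is the chart obtained from the same signs by joining $u$ to all the integer points of $e$. Theorem \ref{viro} gives the result.~\findemo

\begin{lemma}\label{sym harnack}
If $\Delta$ is invariant under $(i,j)\mapsto(j,i)$, there is a Harnack polynomial with Newton polygon $\Delta$ such that $f(x,y)=f(y,x)$.
\end{lemma}
\textit{Proof. }Lift the integer points of $\Delta$ by the positive definite form $Q(i,j)=i^2+j^2-ij/\sqrt2$. Each cell of the resulting convex subdivision is inscribed in a $Q$-circle and contains no integer point other than its vertices. So it is a primitive triangle or a parallelogram of area $1$. In the second case its sides $(u_1,u_2)$ and $(v_1,v_2)$ are $Q$-orthogonal. Since $\sqrt2$ is irrational, this implies $u_1v_2+u_2v_1=0$, which contradicts $u_1v_2-u_2v_1=\pm1$. Hence the subdivision is a primitive triangulation, and we can take $f=\sum(-1)^{ij}\theta^{Q(i,j)}x^iy^j$.~\findemo

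\section{Blocks and their ovals}\label{blocks}

\subsection{Blocks}

\begin{defi}
Let $m\ge3$ be odd. A block of height $m$ is a maximal polynomial whose Newton polygon has vertices $(0,m)$, $(a,0)$ and $(b,0)$, where $a<b$ are prime to $m$. The segment $[a,b]$ is its base. The block is of type $(m,\ell)$ if $a=-1$ and $b=\ell m+1$, with $\ell\ge 1$.
\end{defi}

The substitution $f\mapsto x^{km}f(x,x^{-k}y)$ shifts the base by $km$. We call it a \textit{shear}. It preserves the trees of ovals.

The two non-horizontal edges of a block are primitive. As $m$ is odd, each of them gives exactly one end of the curve $\{f=0\}$ in the half-plane $x>0$. So the curve has exactly one non-compact component in this half-plane, which runs from $x=0$ to $x=+\infty$. We call it the \textit{spine}. In the toric surface the points of the two edges thus lie on the same component. Therefore \textit{a block with Newton polygon $\Delta$ has exactly $I(\Delta)$ ovals}.

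An oval is called \textit{high} if it lies in $x>0$ above the spine, that is, on the same side of it as the points $(1,y)$ with $y$ large. Any given oval becomes high after a substitution $(x,y)\mapsto(\pm x,\pm y)$, and shears preserve high ovals.

By Lemma \ref{bridge}, a patchwork of blocks of the same height with adjacent bases is a block. Its ovals are those of the pieces, its spine is the union of their spines, and high ovals remain high. In particular, by attaching a Harnack polynomial on the right, we can replace a block of type $(m,\ell)$ by a block of type $(m,\ell')$ for any $\ell'>\ell$. This only adds empty ovals.

\begin{defi}
We denote by $N(m,\ell)$ the number of rooted trees which are the tree of an oval of some block of type $(m,\ell)$.
\end{defi}
By the preceding remark, $N(m,\ell)$ is non-decreasing in $\ell$.

\subsection{Enclosing ovals}

\begin{prop}\label{enclose}
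For $k=1,\dots,K$, let $f_k$ be a block of type $(m,\ell_k)$ and $O_k$ an oval of $f_k$. Let
$$\ell\ \ge\ \sum_{k=1}^K(\ell_k+1)+4m .$$
Then there is a block of type $(m+2,\ell)$ whose ovals are the ovals of the $f_k$, with unchanged trees, some empty ovals, and one more oval $O$. The ovals $O_1,\dots,O_K$ lie inside $O$ and outside each other.
\end{prop}
\textit{Proof. }We may assume that each $O_k$ is high and that the coefficient of $y^m$ in $f_k$ is $1$. Put $L_k=\sum_{j\le k}(\ell_j+1)$. Shear $f_k$ so that its base is $[L_{k-1}m-1,\ (L_k-1)m+1]$. Two consecutive bases are then separated by a gap of odd length $m-2$.

Let $b_0=(L_K-1)m+1$ and $a=2-2m(m+2)$. Since $m(m+2)$ is odd, there is an integer $b\equiv2$ modulo $m(m+2)$ such that $b-b_0$ is odd and $0<b-b_0<2m(m+2)$. Put
$$v=(0,m),\qquad v'=(1,m+2),\qquad v_a=(a,0),\qquad v_b=(b,0).$$
The gaps and the segments $[a,-1]$ and $[b_0,b]$ have odd lengths, and their ends are prime to $m$. By Lemmas \ref{harnack} and \ref{rescale}, we can put Harnack polynomials on the triangles with apex $v$ over these segments, so that they agree with the $f_k$ and have negative coefficients at $v_a$ and $v_b$. The patchwork is a block $f$ with base $[a,b]$, in which all the $O_k$ are high. Its coefficients are positive at $v$ and negative at $v_a$ and $v_b$. So both ends of its spine lie in the quadrant $(+,+)$.

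The point $v$ is interior to the triangle $\Delta'=v'v_av_b$. It gives a convex subdivision of $\Delta'$ into $vv_av_b$, $vv'v_a$ and $vv'v_b$. All the edges of the last two triangles are primitive, since $a-1\equiv b-1\equiv 1$ modulo $m+2$. Put on them Harnack polynomials which agree with $f$ and have coefficient $-1$ at $v'$. In both of them the sign at $v$ is opposite to the signs at the two other vertices, so $\sigma(v)=(+,+)$. Hence the two arcs around $v$ close the spine of $f$ into an oval $O$. The ovals inside $O$ are the high ovals of $f$.

The three polynomials have together $I(\Delta')-1$ ovals. Besides these and $O$, the patchwork has a component which meets the non-horizontal edges of $\Delta'$. So it is maximal. After division by $x$ and a shear, it is a block of height $m+2$ with base $[1,\ \ell'(m+2)+1]$, where
$$\ell'=\frac{b-a}{m+2}\le L_K+4m .$$
It remains to attach Harnack polynomials in order to extend the base to $[-1,\ \ell(m+2)+1]$.~\findemo

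\begin{cor}\label{product}
Let $\ell'\ge K(\ell+1)+4m$, and let $V$ be the number of ovals of a block of type $(m+2,\ell')$. Then
$$N(m+2,\ell')\ \ge\ \big(N(m,\ell)/V\big)^K .$$
\end{cor}
\textit{Proof. }Each $K$-tuple of trees counted by $N(m,\ell)$ gives an oval $O$. The tree of $O$ has at most $V$ vertices, and each member of the tuple is the full subtree below one of them. So at most $V^K$ tuples give the same tree.~\findemo

\section{Perturbation of a multiple hyperelliptic curve}\label{multiple}

The aim of this section is the following statement.

\begin{prop}\label{fold}
Let $g\ge2$ and let $f$ be a block of type $(m,4g-3)$. Then there is a block of type $(2m+1,g+1)$ which has, for each oval of $f$, an oval with the same tree.
\end{prop}

We take a maximal hyperelliptic curve $\Gamma$ of genus $g$ with multiplicity $m$, together with a rational curve $X$. Along a compact part of $\Gamma$, we perturb this union in the manner of Harnack. Near the point at infinity of $\Gamma$, the perturbation reproduces the curve $\{f=0\}$. There are three small positive parameters $\delta$, $\varepsilon$ and $\eta$, chosen in this order. We put $n=2g+2$.

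\subsection{Construction of auxiliary curves}\label{aux}

\textbf{The curves $\Gamma$ and $X$. }Choose distinct positive numbers $s_1,\dots,s_n$ with sum $1$, and write
$$\prod_{k=1}^n(s+s_k)=A(s^2)+s\,q(s^2).$$
The polynomials $A$ and $q$ are monic, of degrees $g+1$ and $g$, with positive coefficients. By the Hermite--Biehler theorem, their roots are negative and simple. Moreover $A(x)^2-xq(x)^2=\prod(x-s_k^2)$. Let $p=q^2-\kappa$ with $\kappa>0$ small. Then $p$ has $2g$ simple negative roots, and $A^2-xp$ has $n$ simple positive roots. Consider the curves
$$\Gamma:\ y^2=xp(x)\qquad\textrm{and}\qquad X:\ y=A(x).$$
The real part of $\Gamma$ consists of $g$ ovals in $x<0$ and of the branch
$$B:\quad x=t^2,\quad y=t\sqrt{p(t^2)},\qquad t\in\R,$$
which is completed by one point $t=\infty$.

Put $\alpha=A(x)-y$ and $\beta=A(x)+y$. On $\Gamma$, the function $\alpha$ has $n$ simple zeros, all on the half $t>0$ of $B$. They are the intersection points of $\Gamma$ and $X$. The function $\beta$ has $n$ simple zeros, all on the half $t<0$. The quotient $\psi=\alpha/\beta$ is equal to $1$ at $t=0$ and at $t=\infty$.

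For $s\ge n$, let $\varphi_s=x^{s/2}$ if $s$ is even and $\varphi_s=x^{(s-2g-1)/2}y$ if $s$ is odd. Near the point at infinity of $\Gamma$, the functions
\begin{equation}\label{asympt}
\alpha/t^n,\qquad \beta/t^n,\qquad \varphi_s/t^s
\end{equation}
are analytic in $1/t$, and they take the value $1$ at this point.

\textbf{The curve $Z_0$. }Let
$$E_0(w)=\sum_{i\ \mathrm{even}}\delta^{i^2}w^{m-i},\qquad E_1(w)=\sum_{i\ \mathrm{odd}}\delta^{i^2}w^{m-i},$$
where $0\le i\le m$. The function $\Phi=E_1/E_0$ is odd and is positive for $w>0$. It has a simple zero at $\infty$ and a simple pole at $0$. For small $\delta$ and $1\le i\le m-1$, we have $\Phi(\delta^{2i})\le3\delta$ if $i$ is even, and $\Phi(\delta^{2i})\ge1/(3\delta)$ if $i$ is odd. So, as $w$ decreases from $+\infty$ to $0$, the function $\Phi$ passes through $m-1$ extrema. They are alternately maxima with value at least $1/(3\delta)$ and minima with value at most $3\delta$. With their opposites they exhaust the critical points of $\Phi$, and they are simple, since $\Phi$ has degree at most $m$.

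Fix $\delta$ so small that $1$ and the absolute values of all the critical values of $\psi$ on $\R\Gamma$ lie strictly between $3\delta$ and $1/(3\delta)$. This is possible because the zeros and poles of $\psi$ are simple. Let $Z_0\subset\R\Gamma\times\R P^1$ be the curve
$$\alpha E_0(w)-\beta E_1(w)=0,\qquad\textrm{that is,}\qquad \psi=\Phi(w).$$
It is nonsingular, since $\psi$ and $\Phi$ have no common critical value. Over a point where $3\delta<|\psi|<1/(3\delta)$, it has $m$ distinct points, and their coordinates $w$ have the sign of $\psi$. We number these \textit{sheets} from $1$ to $m$ by decreasing $|w|$. The rest of $\R\Gamma$ consists of one interval around each zero of $\alpha\beta$, on which $\psi$ has no critical point. The shape of $\Phi$ now gives the following description.
\begin{itemize}
\item[(a)] Over each oval of $\Gamma$, the sheets form $m$ circles.
\item[(b)] At each zero of $\alpha$, the sheet $1$ passes through $w=\infty$. For even $i$ with $2\le i\le m-1$, the sheets $i$ and $i+1$ join each other on either side of the zero, and are not real in between.
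\item[(c)] At each zero of $\beta$, the sheet $m$ passes through $w=0$. For odd $i\le m-2$, the sheets $i$ and $i+1$ join each other on either side of the zero, and are not real in between.
\end{itemize}
Taking $\psi=1$, we also see that $E_0-E_1$ has $m$ simple positive roots.

\textbf{The polynomial $P$. }Let $\Delta_P$ be the triangle with vertices $(0,m)$, $(0,0)$ and $(4gm,0)$.

\begin{lemma}\label{P}
There is a polynomial
$$P(\tau,w)=\sum_{i=0}^m\sum_{s=0}^{4gi}c_{s,i}\,\tau^sw^{m-i},$$
non-degenerate with Newton polygon $\Delta_P$, with the following properties.
\begin{itemize}
\item $P(0,w)=E_0(w)-E_1(w)$.
\item Both non-horizontal edges are laced, with initial quadrant $(+,+)$ at $(0,m)$. Their other quadrant is $(-,+)$.
\item An arc in the half-plane $\tau>0$ joins the largest root at $\tau=0$ to the largest root at $\tau=+\infty$.
\item $P$ has $I(\Delta_P)$ ovals, and the trees of the ovals of $f$ occur among their trees.
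\end{itemize}
\end{lemma}
\textit{Proof. }Write $f$ in the variables $(\tau,w)$, and shear it so that its base is $[m-1,\ (4g-2)m+1]$. The rest of $\Delta_P$ consists of two triangles. By Lemma \ref{harnack}, they carry Harnack polynomials with $\sigma(0,m)=(+,+)$ whose truncations to the two non-horizontal edges of $\Delta_P$ are $E_0-E_1$ and $\prod_{k=1}^m(w-k\tau^{4g})$. The base of $f$ has odd length, so a rescaling of $f$ agrees with both of them. Let $P$ be the patchwork, with $\nu=0$ on the left triangle. It is maximal by Lemma \ref{bridge}, and it has the first two properties.

In the half-plane $\tau>0$, the arcs of Definition \ref{laced} use all the ends of the curve except the first one on each of the two edges. These two ends are therefore joined to each other. So the points of both edges lie on one component, and the other $I(\Delta_P)$ components are ovals.~\findemo

\subsection{Insertion of the block along $\Gamma$}\label{insertion}

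Define polynomials $G_i(x,y)$ by
$$G=\sum_{i=0}^mG_i\,w^{m-i}=\alpha E_0(w)-\beta E_1(w)+\sum_{i=1}^m\sum_{s=1}^{4gi}c_{s,i}\,\varepsilon^s\varphi_{n+s}\,w^{m-i}.$$
Note that $G_0=\alpha$. Let $Z$ be the real curve $G=0$ over $\R\Gamma$, where we use the fiber coordinate $w/t^{4g}$ near $t=\infty$.

\begin{lemma}\label{Z}
Let $T$ be large, $\rho$ small, and then $\varepsilon$ small. The curve $Z$ is nonsingular, and up to a small isotopy it coincides
\begin{itemize}
\item with $Z_0$ over the ovals of $\Gamma$ and over $|t|\le T$,
\item with the curve $P(\tau,w)=0$ over $|\tau|\ge\rho$, where $\tau=\varepsilon t$.
\end{itemize}
Over each of the two remaining intervals of $B$, it consists of $m$ disjoint graphs.
\end{lemma}
\textit{Proof. }By (\ref{asympt}) and the first property of $P$, on $B$ we have
$$t^{-n}G=\sum_{i=0}^m\sum_{s=0}^{4gi}c_{s,i}\,\tau^s\big(1+r_{s,i}(1/t)\big)w^{m-i},$$
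where the functions $r_{s,i}$ are analytic near $0$, vanish at $0$, and do not depend on $\varepsilon$. If $|t|\ge T$ and $|\tau|\le\rho$, this polynomial in $w$ is close to $E_0-E_1$, so it has $m$ simple real roots. The same holds for the equation of $Z_0$ when $|t|\ge T$, and for $P$ when $|\tau|\le\rho$.

Now let $\varepsilon$ tend to $0$. Over the ovals and over $|t|\le T$, the equation of $Z$ converges with its derivatives to that of $Z_0$. Over $|\tau|\ge\rho$ we have $1/t=\varepsilon/\tau$, so $t^{-n}G$ converges with its derivatives to $P$. After division by $\tau^{4gm}$, this holds up to $\tau=\infty$ in the coordinates $(1/\tau,\,w/\tau^{4g})$. Both limit curves are nonsingular, which proves the lemma.~\findemo

\subsection{Perturbation of the multiple curve}

Consider the polynomial
$$F=\sum_{i=0}^m\eta^i\,x^i\,G_i(x,y)\,\big(y^2-xp(x)\big)^{m-i}.$$
For $\eta=0$ it defines the curve $X+m\Gamma$. Let $\Delta_X$ and $\Delta_\Gamma$ be the Newton polygons of $X$ and $\Gamma$. The polygon $\Delta=\Delta_X+m\Delta_\Gamma$ has the five vertices
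$$v_0=(0,2m+1),\quad v=(0,2m),\quad (m,0),\quad \big((2g+1)m+g+1,\,0\big),\quad v'=(g+1,2m).$$
The edges $v_0v$ and $v_0v'$ are primitive. Denote by $e$ and $e'$ the edges which go down from $v$ and $v'$. Both have integer length $m$.

The monomials of $G_i$ are of the form $x^k$ with $0\le k\le 2gi+g+1$, or $x^ky$ with $0\le k\le2gi$. So the Newton polygon of $x^iG_i$ lies in $\Delta_X+i\Delta_\Gamma$, and for small $\eta$ the Newton polygon of $F$ is $\Delta$. Pick's formula gives
$$I(\Delta_P)=2gm^2-2gm-m+1,\qquad I(\Delta)=2gm^2+mn-gm-m .$$
Hence
\begin{equation}\label{genus}
I(\Delta)=gm+m(n-1)+(m-1)+I(\Delta_P).
\end{equation}

\begin{lemma}\label{F}
For small $\eta$, and after an arbitrarily small change of its coefficients, $F$ is non-degenerate and has the following properties.
\begin{itemize}
\item[(i)] It has $I(\Delta)$ ovals, and the trees of the ovals of $f$ occur among their trees.
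\item[(ii)] The edges $e$ and $e'$ are laced, with initial quadrant $(+,+)$ at $v$ and $v'$ respectively.
\item[(iii)] In $\Delta^{(+,+)}$, an arc of the chart joins the first point of $e$ to the edge $v_0v$, and another one joins the first point of $e'$ to the edge $v_0v'$.
\end{itemize}
\end{lemma}
\textit{Proof. }We work in the toric surface associated to $\Delta$. There the curves $X$ and $\Gamma$ are nonsingular and transversal to the toric boundary. They meet only at the $n$ zeros of $\alpha$, and they do so transversally. The points $t=0$ and $t=\infty$ of $\Gamma$ lie on the divisors of $e$ and $e'$.

\textit{The real curve $F=0$.} Outside a neighborhood of $\Gamma$, it is a small deformation of $\R X$. Near $\Gamma$ we use the transversal coordinate $u=y^2/x-p(x)$. At $t=0$ the pair $(y,u)$ is a system of local coordinates, and at $t=\infty$ so is the pair $(x^g/y,\,u/x^{2g})$. In both cases the first coordinate defines the toric boundary. With $u=\eta w$ we have
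$$F=(\eta x)^m\sum_{i=0}^m G_i(x,y)\,w^{m-i}.$$
The $G_i$ are regular at $t=0$. The quotients $G_i/x^{g+1+2gi}$ are regular at $t=\infty$, and for $i=0$ this quotient does not vanish there. So, away from the zeros of $\alpha$, all the solutions of $F=0$ near $\Gamma$ have a bounded fiber coordinate $w$ (or $w/x^{2g}$ near $t=\infty$). Wherever this coordinate is bounded, the equation converges with its derivatives to that of $Z$ as $\eta\to0$.

Near a zero of $\alpha$, use the coordinates $(\alpha,u)$. It remains to describe the solutions for which $z=1/w$ is small. They satisfy
$$uz=\eta,\qquad \alpha+G_1z+\dots+G_mz^m=0.$$
The second equation does not involve $\eta$, and it determines $\alpha$ as a smooth function of $(u,z)$. So the curve is a graph over the hyperbola $uz=\eta$. The axis $z=0$ corresponds to $X$, and the axis $u=0$ to the sheet $1$ of $Z$. Thus the half-branch of $X$ with $u>0$ is joined to the half-branch of the sheet $1$ with $w>0$, and the two other half-branches are joined to each other. Each of the conditions $u>0$ on $X$ and $w>0$ on the sheet $1$ is equivalent to $A(x)^2>xp(x)$. So two joined half-branches lie on the same side of the zero of $\alpha$.

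We have shown that the real curve $F=0$ is obtained from $\R X$ and from a copy of $Z$ drawn along $\R\Gamma$, by joining $X$ to the sheet $1$ on either side of each zero of $\alpha$. It is nonsingular and transversal to the toric boundary. A small generic change of the coefficients makes $F$ non-degenerate and does not change this picture.

\textit{Proof of (i).} By (a), (b), (c) and Lemma \ref{Z}, we find the following ovals.
\begin{itemize}
\item There are $gm$ ovals along the ovals of $\Gamma$.
\item Between two consecutive zeros of $\alpha$, there is one oval formed by $X$ and the sheet $1$, and one for each pair of sheets $(i,i+1)$ with $i$ even. Between two consecutive zeros of $\beta$, there is one for each pair with $i$ odd. This gives $m(n-1)$ ovals.
\item For even $i$, the sheets $i$ and $i+1$ beyond the last zero of $\alpha$ form an arc with both ends over $t=T$. By Lemma \ref{P}, the $i$-th and $(i+1)$-th roots of $P(0,w)$ are joined by an arc in $\tau>0$. These two arcs form an oval. The same happens for odd $i$ on the side $t<0$. This gives $m-1$ ovals.
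\item The $I(\Delta_P)$ ovals of $P$ lie over $|\tau|>\rho$. They are reproduced together with their interiors in the half-plane $x>0$, so they keep their trees.
\end{itemize}
By (\ref{genus}), this makes $I(\Delta)$ ovals. There is no other one, since one more component meets the divisor of $e$.

\textit{Proof of (ii) and (iii).} The halves $t>0$ and $t<0$ of $B$ lie in the quadrants $(+,+)$ and $(+,-)$. On $e$ and $e'$, the points are numbered by decreasing values of $y^2/x$ and of $y^2/x^{2g+1}$, that is, by decreasing fiber coordinate.

Start from $t=0$. The sheets $i$ and $i+1$ join before the first zero of $\alpha$ if $i$ is even, and before the first zero of $\beta$ if $i$ is odd. So $e$ is laced as stated. On the side $t>0$, the sheet $1$ joins $X$ before the first zero of $\alpha$, and the curve returns along $X$ to the point $(0,A(0))$. This is the first arc of (iii).

The edge $e'$ is laced as stated because the edge of $P$ at $\tau=\infty$ is. Start from the first point of $e'$ on the side $t>0$. The curve follows the arc given by the third property in Lemma \ref{P}, then the sheet $1$ down to the last zero of $\alpha$, and then goes to infinity along $X$. This is the second arc of (iii).~\findemo

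\subsection{Return to a triangle}

\textit{Proof of Proposition \ref{fold}. }Put $v_-=(-1,0)$ and $v_+=\big((g+1)(2m+1)+1,\,0\big)$. The triangle $\Delta^*=v_0v_-v_+$ is the Newton polygon of the blocks of type $(2m+1,g+1)$. It is the union of the following five polygons:
\begin{itemize}
\item the pentagon $\Delta$,
\item the triangle $\Delta_-$ spanned by $e$ and $v_-$, and the triangle $\Delta_+$ spanned by $e'$ and $v_+$,
\item the primitive triangles $v_0vv_-$ and $v_0v'v_+$.
\end{itemize}
This subdivision is convex: take $\nu=0$ on $\Delta$ and $\nu(v_\pm)=1$.

Put $F$ on $\Delta$. By Lemma \ref{harnack}, there are Harnack polynomials on $\Delta_-$ and $\Delta_+$ which agree with $F$ on $e$ and $e'$, and such that $\sigma(v)$ and $\sigma(v')$ respectively are equal to $(+,+)$. The trinomials on the two primitive triangles are then determined.

The edge $e$ is laced from both sides with the same initial quadrant. So the arcs of Definition \ref{laced} form $m-1$ ovals. Next, consider the quadrant $(+,+)$. The first point of $e$ is joined to the edge $v_0v$ by Lemma \ref{F}(iii), and to the edge $vv_-$ by the arc of $\Delta_-$ around $v$. In a given quadrant, the chart of a trinomial on a primitive triangle is empty or is a single arc. So the arc in $v_0vv_-$ closes this path into one more oval. In the same way we get $m$ ovals along $e'$.

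Therefore the patchwork has at least
$$I(\Delta)+I(\Delta_-)+I(\Delta_+)+2m=I(\Delta^*)$$
ovals, and another component which meets the non-horizontal edges of $\Delta^*$. So it is a block of type $(2m+1,g+1)$. It contains the ovals of $F$ with their trees.~\findemo

\begin{cor}\label{iterate}
For $\lambda\ge1$ one has $N(2m+1,\lambda+3)\ge N(m,4\lambda+3)$. Moreover, if $\ell\le4^r+3$, then every tree of an oval of a block of type $(m,\ell)$ is the tree of an oval of a block of type $\big(2^r(m+1)-1,\,4\big)$.
\end{cor}
\textit{Proof. }Extend a block of type $(m,4\lambda+3)$ to a block of type $(m,4\lambda+5)$, and apply Proposition \ref{fold} with $g=\lambda+2$. For the second statement, do this $r$ times.~\findemo

\section{Enumeration of real schemes}\label{count}

\subsection{Prohibitions}

The upper bound is the standard one (compare \cite{OK}).

\begin{prop}\label{upper}
For $d\ge2$ one has $P_d\le2^{d^2}$.
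\end{prop}
\textit{Proof. }A nonsingular pseudoholomorphic curve of degree $d$ has genus $\frac{(d-1)(d-2)}2$. So its real part has at most $l=\frac{(d-1)(d-2)}2+1$ components, and it contains a pseudo-line if and only if $d$ is odd. The arrangement of the ovals is determined by a balanced word of at most $2l$ brackets. Completing such a word with closing brackets up to length $2l$ is injective. So there are at most $2^{2l}\le2^{d^2}$ real schemes.~\findemo

\subsection{Construction of symmetric $M$-curves}

\begin{prop}\label{plane}
Let $f$ be a block of type $(m,4)$, and let $d\ge5m+2$. Then there is a nonsingular symmetric algebraic $M$-curve of degree $d$ which has, for each oval of $f$, an oval with the same tree. In particular $S_d\ge N(m,4)/d^2$.
\end{prop}
\textit{Proof. }Shear $f$ so that its base is $[m-1,5m+1]$, and attach a Harnack polynomial on the triangle with vertices $(0,m)$, $(0,0)$ and $(m-1,0)$. By Lemma \ref{bridge} we get a maximal polynomial $\tilde f$. Put $f_1(x,y)=x^d\tilde f(1/x,y/x)$. This is a projective change of coordinates, and the Newton polygon of $f_1$ has vertices
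$$(d,0),\qquad(d-5m-1,0),\qquad(d-m,m).$$
It is a corner of the Newton triangle of degree $d$, cut off by a primitive segment. It is disjoint from its image under $(i,j)\mapsto(j,i)$.

Put a symmetric Harnack polynomial $f_0$ on the pentagon between these two corners (Lemma \ref{sym harnack}). Rescale $f_1$ so that it agrees with $f_0$. Then patchwork $f_0$, $f_1(x,y)$ and $f_1(y,x)$ with a symmetric function $\nu$. By Lemma \ref{bridge} we obtain a nonsingular $M$-curve of degree $d$. It is invariant under the reflection which exchanges $x$ and $y$, and it contains the ovals of $f$ with their interiors.

Finally, a real scheme of degree $d$ has fewer than $d^2$ ovals, so it accounts for fewer than $d^2$ of the trees counted by $N(m,4)$.~\findemo

\begin{prop}\label{any tree}
Any arrangement of $n\ge 1$ ovals of depth at most $h$ is formed by some of the ovals lying inside one oval of a block of type $(m,4)$, with $m+1\le66\,h^2\sqrt n$.
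\end{prop}
\textit{Proof. }Add one oval around the whole arrangement, and add nests inside the empty ovals, so as to get a rooted tree whose leaves are all at distance $h$ from the root. It has at most $nh+1$ vertices. To each leaf, assign an oval of a Harnack block of type $(3,1)$. Such a block has five ovals. Going towards the root, apply Proposition \ref{enclose} at each of the other vertices. We obtain a block of type $(2h+3,\ell)$ with $\ell\le(nh+1)(8h+5)\le26\,nh^2$. The least $r$ with $4^r\ge26\,nh^2$ satisfies $2^r\le11\,h\sqrt n$. Corollary \ref{iterate} gives a block with $m+1=2^r(2h+4)\le66\,h^2\sqrt n$.~\findemo

\subsection{The lower bound}

Corollary \ref{product} is useful only when $N(m,\ell)$ is much larger than the number of ovals. The next lemma provides a starting point.

\begin{lemma}\label{start}
One has $N(9,62812)\ge2^{63}$.
\end{lemma}
\textit{Proof. }We apply Proposition \ref{enclose} three times. Each application creates exactly one new non-empty oval. From a Harnack block of type $(3,1)$ we get a block of type $(5,14)$ with exactly one non-empty oval. For $1\le j\le64$, from $j$ copies of it we get a block of type $(7,980)$ whose non-empty ovals are an oval $O_j$ and $j$ ovals inside it.

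Let $J$ be a non-empty subset of $\{1,\dots,64\}$. Enclose the ovals $O_j$ with $j\in J$ in an oval $O$ of a block of type $(9,62812)$. This is possible since $64\cdot981+28=62812$. The outermost non-empty ovals inside $O$ are the $O_j$, and $O_j$ contains exactly $j$ non-empty ovals. So the tree of $O$ determines $J$.~\findemo

\begin{prop}\label{lower}
For $d\ge2^{17}$ one has $\log_2S_d\ge2^{-30}d^2$.
\end{prop}
\textit{Proof. }Define
$$m_0=9,\qquad\lambda_0=62809,\qquad m_{k+1}=2m_k+5,\qquad\lambda_{k+1}=4\lambda_k+m_k+16,$$
and put $h_k=\log_2N(m_k,\lambda_k+3)$. We have $m_k=14\cdot2^k-5$, and
$$\frac{\lambda_k}{4^k}\le\lambda_0+\sum_{j\ge0}\frac{14\cdot2^j+11}{4^{j+1}}<\lambda_0+11<4^8.$$

The number of ovals of a block of type $(m_k+2,\,4\lambda_{k+1}+3)$ is less than the area of its Newton triangle. So it is at most
$$(m_k+2)^2(2\lambda_{k+1}+2)\le2^{4k+28}.$$
Since $4\lambda_{k+1}+3\ge16(\lambda_k+4)+4m_k$, we can apply Corollary \ref{product} with $K=16$, and then Corollary \ref{iterate}. This gives
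$$h_{k+1}\ \ge\ 16\,(h_k-4k-28).$$
By Lemma \ref{start} we have $h_0\ge63$. Hence for all $k$
$$\frac{h_k}{16^k}\ \ge\ 63-\sum_{j\ge0}\frac{4j+28}{16^j}\ >\ 32 .$$

Now apply Corollary \ref{iterate} with $r=k+8$. For $m=2^{k+8}(m_k+1)-1$ we obtain
$$\log_2N(m,4)\ge32\cdot16^k\qquad\textrm{and}\qquad5m+2<2^{2k+15}.$$
Given $d\ge2^{17}$, choose $k\ge1$ such that $2^{2k+15}\le d<2^{2k+17}$. Proposition \ref{plane} gives
$$\log_2S_d\ \ge\ 32\cdot16^k-(4k+34)\ \ge\ 16^{k+1}\ >\ 2^{-30}d^2 .$$
\findemo

\small
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{GJKW26}

\bibitem[Bru07]{Br} E. Brugall\'e. Symmetric plane curves of degree 7: pseudoholomorphic and algebraic classifications. \textit{J. Reine Angew. Math.}, 612:129--171, 2007. arXiv:math/0404030.

\bibitem[Dem26]{De} A. Demory. Non-primitive combinatorial patchworking of maximal real algebraic plane curves. arXiv:2612.02308, 2026.

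\bibitem[GJKW26]{GJKW} Z. Geiselmann, M. Joswig, L. Kastner and M. Wack. Complete enumeration of maximal T-curves in degrees eight and nine. arXiv:2611.16659, 2026.

\bibitem[GR10]{GR} P. D. Gonz\'alez P\'erez and J.-J. Risler. Multi-Harnack smoothings of real plane branches. \textit{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 43, 2010. arXiv:0808.0157.

\bibitem[Haa97]{Haa} B. Haas. \textit{Real algebraic curves and combinatorial constructions}. PhD thesis, Basel and Strasbourg, 1997.

\bibitem[Har76]{Har} A. Harnack. Ueber die Vieltheiligkeit der ebenen algebraischen Curven. \textit{Math. Ann.}, 10:189--198, 1876.

\bibitem[Hil02]{Hil} D. Hilbert. Mathematical problems. \textit{Bull. Amer. Math. Soc.}, 8:437--479, 1902.

\bibitem[Ite95]{It} I. Itenberg. Counter-examples to Ragsdale conjecture and T-curves. In \textit{Real algebraic geometry and topology (East Lansing, MI, 1993)}, Contemp. Math. 182, pages 55--72. Amer. Math. Soc., 1995.

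\bibitem[KO04]{KO} V. M. Kharlamov and S. Yu. Orevkov. The number of trees half of whose vertices are leaves and asymptotic enumeration of plane real algebraic curves. \textit{J. Combin. Theory Ser. A}, 105:127--142, 2004.

\bibitem[OK00]{OK} S. Yu. Orevkov and V. M. Kharlamov. Asymptotic growth of the number of classes of real plane algebraic curves when the degree increases. \textit{Zap. Nauchn. Sem. POMI}, 266:218--233, 2000; \textit{J. Math. Sci.}, 113(5):666--674, 2003. arXiv:math/0002213.

\bibitem[Ore02]{O1} S. Yu. Orevkov. Classification of flexible $M$-curves of degree 8 up to isotopy. \textit{Geom. Funct. Anal.}, 12:723--755, 2002.

\bibitem[Ore12]{O2} S. Yu. Orevkov. Some examples of real algebraic and real pseudoholomorphic curves. In \textit{Perspectives in analysis, geometry, and topology}, Progr. Math. 296. Birkh\"auser, 2012.

\bibitem[Ore21]{O3} S. Yu. Orevkov. Algebraically unrealizable complex orientations of plane real pseudoholomorphic curves. \textit{Geom. Funct. Anal.}, 31, 2021. arXiv:2010.09130.

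\bibitem[Vir84]{V1} O. Ya. Viro. Gluing of plane real algebraic curves and constructions of curves of degrees 6 and 7. In \textit{Topology (Leningrad, 1982)}, Lecture Notes in Math. 1060, pages 187--200. Springer, 1984.

\bibitem[Vir06]{V2} O. Ya. Viro. Patchworking real algebraic varieties. arXiv:math/0611382, 2006.

\bibitem[Wim23]{Wi} A. Wiman. \"Uber die reellen Z\"uge der ebenen algebraischen Kurven. \textit{Math. Ann.}, 90:222--228, 1923.

\end{thebibliography}
\end{document}
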